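\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{{\bf\underline{Step #1}:}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Nonlocal relaxation of coercive functionals\\ with finite energy density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the relaxation of $u\mapsto\int_\Omega f(\nabla u)\,dx$ with respect to weak convergence in $W^{1,p}$, for finite, $p$-coercive densities whose growth exponent exceeds $p$. We prove that the relaxed functional need not be an integral functional. For every $p<\infty$ and for maps from $\RR^N$ to $\RR^M$, $N\geq3$, $M\geq4$, there is a real-analytic density of polynomial growth whose relaxation is nonlocal already on $C_c^\infty$. The cause is a family of singular fibers which lower the energy, cannot end, and impose an exact differential constraint.
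\end{abstract}

\section{Introduction}

This article concerns the question whether relaxation preserves the integral form of a functional whose density is finite, but has different growth from above and from below. For a bounded open set $\Omega\subset\RR^N$, let
\[
 F(u;\Omega):=\int_\Omega f(\nabla u)\,dx,\qquad u\in W^{1,p}(\Omega;\RR^M),
\]
where
\begin{equation}\label{f0}\tag{f:0}
 f:\RR^{M\times N}\to[0,\infty)\ \text{is continuous}
\end{equation}
and, for some $C>0$, $1<p\leq q<\infty$ and all $\xi\in\RR^{M\times N}$,
\begin{alignat}{2}
 &\text{(growth)}\qquad && f(\xi)\leq C|\xi|^q+C,\label{f1}\tag{f:1}\\
 &\text{(coercivity)}\qquad && f(\xi)\geq \tfrac1C|\xi|^p-C.\label{f2}\tag{f:2}
\end{alignat}
The relaxed functional is
\[
 \bar F(u;\Omega):=\inf\Big\{\liminf_{j\to\infty}F(u_j;\Omega)\ \Big|\ u_j\rightharpoonup u\text{ weakly in }W^{1,p}(\Omega;\RR^M)\Big\}.
\]
The integral representation problem asks for a density $V$ such that
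\begin{equation}\label{rep}
 \bar F(u;\Omega)=\int_\Omega V(x,u,\nabla u)\,dx .
\end{equation}
Whatever $V$ is, \eqref{rep} implies that
\begin{equation}\label{add}
 \bar F(u_1+u_2;\Omega)+\bar F(0;\Omega)=\bar F(u_1;\Omega)+\bar F(u_2;\Omega)
\end{equation}
for all $u_1,u_2\in C_c^\infty(\Omega;\RR^M)$ with disjoint supports.

For $q=p$, \eqref{rep} holds with the quasiconvex envelope of $f$, by the work of \textsc{Dacorogna} \cite{Da82} and of \textsc{Acerbi} and \textsc{Fusco} \cite{AF84}. For $q>p$, the energy spent in joining two sequences with a cut-off function is no longer under control, and \textsc{Ball} and \textsc{Murat} \cite{BM84} showed that new phenomena occur. Integral representations have since been obtained under additional structure, for instance for densities comparable to a convex function \cite{AM11,DG16} and for certain densities with determinant constraints \cite{AM08,CD15}; see also \cite{Sy10} for $p>N$. If, following \textsc{Marcellini} \cite{Ma86}, the approximating maps are required to lie in $W^{1,q}_\loc$, the relaxed energy is given by a measure for $q<pN/(N-1)$ \cite{FM97,BFM98}. To our knowledge, it has remained open for every $p$ whether \eqref{f0}--\eqref{f2} alone imply \eqref{rep}.

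The examples of nonlocal limits known to us lie outside this framework. The closest one, due to \textsc{Acerbi} and \textsc{Dal Maso} \cite{AD94}, concerns the approximation of a discontinuous map by smooth ones, and it needs weak coercivity. In \cite{DFL10} the density depends on $u$ and is not coercive in the gradient. In \cite{BB98,KK16} the nonlocal effect is produced by a limit of heterogeneous structures.

Our starting point is an example of \textsc{Kr\"omer} \cite[Section~3]{Kr12} for vector fields subject to $\partial_Nu^N=0$. There, the microstructure that lowers the energy in one horizontal layer is forced to continue vertically, and it is incompatible with the state prescribed in a second layer. The same paper shows how fragile this obstruction is: if the constraint holds only approximately, the microstructure can be cut off in $x_N$ at no cost. A finite density cannot impose an exact constraint at bounded gradients, so we impose one at infinity. Our density favors a microstructure of vertical fibers on which the gradient blows up. We show that in a map of finite energy, such a fiber continues vertically and the map is constant along it. A small variation in $x_N$ in one layer thus removes the fibers from all other layers as well.

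Throughout, we assume that
\[
 N\geq3,\qquad M\geq4,\qquad N<p<\infty\qquad\text{and}\qquad q:=10(N+1)p.
\]

\begin{thm}\label{thm:main}
There is a real-analytic function $f$ satisfying \eqref{f0}--\eqref{f2} with the following properties.
\begin{enumerate}
\item[(i)] For every nonempty bounded open set $\Omega\subset\RR^N$, there are maps $u_1,u_2\in C_c^\infty(\Omega;\RR^M)$ with disjoint supports such that
\[
 \bar F(u_1+u_2;\Omega)+\bar F(0;\Omega)\leq\bar F(u_1;\Omega)+\bar F(u_2;\Omega)-\tfrac14|\Omega|.
\]
In particular, \eqref{rep} does not hold on $C_c^\infty(\Omega;\RR^M)$ for any $V$.
\item[(ii)] There are $u\in C^\infty(\RR^N;\RR^M)$ and open boxes $U_1,U_2$ such that
\[
 \bar F(u;U_1\cup U_2)>\bar F(u;U_1)+\bar F(u;U_2).
\]
\end{enumerate}
\end{thm}

The restriction $p>N$ loses nothing. The same $f$ satisfies \eqref{f2} for all smaller exponents, and the proof is unchanged if weak convergence in $W^{1,p}$ is replaced by convergence in $L^1_\loc$.

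The density penalizes the distance to a cone $\cC$, generated by the gradient of a single singular map. In Section~\ref{sec:prelim}, we show that $\cC$ admits no oscillations and almost no exact solutions. This yields an a priori estimate for maps without singular fibers (Proposition~\ref{prop:apriori}). A periodic array of fibers violates that estimate, and an upper bound for $\bar F(0;\Omega)$ follows easily (Proposition~\ref{prop:ub}). The main difficulty is the lower bound, because a competitor could try to interrupt a fiber by tiny regions with moderate gradient, in which $f$ enforces nothing. We rule this out in Section~\ref{sec:lb} (Lemma~\ref{lem:freeze} and Proposition~\ref{prop:reg}).

\section{Preliminary observations}\label{sec:prelim}

We set
\[
 \eps:=\tfrac1p,\qquad a:=1-\eps,\qquad \beta:=\tfrac\eps2,\qquad\text{so that}\quad \beta q=5N+5 .
\]
Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $N$, $M$ and $p$. We write $x=(x',x_N)$ and $z=x_1+ix_2=re^{i\theta}$, and we identify $\RR^M$ with $\CC^2\times\RR^{M-4}$. Let
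\[
 u_*(x):=\big(r^ae^{i\theta},\,r^ae^{2i\theta},\,0\big),\qquad \nabla u_*(x)=:r^{-\eps}X(\theta).
\]
The matrix $X(\theta)$ vanishes outside its upper left $4\times2$ block. For $k=1,2$, the $k$-th complex row of this block is
\begin{equation}\label{row}
 e^{ik\theta}\big(a\,e_\theta+ik\,e_\theta^\perp\big),\qquad e_\theta:=(\cos\theta,\sin\theta),\quad e_\theta^\perp:=(-\sin\theta,\cos\theta),
\end{equation}
and its components with respect to $\partial_z$ and $\partial_{\bar z}$ are
\begin{equation}\label{wirt}
 \tfrac{a+k}2\,e^{i(k-1)\theta}\qquad\text{and}\qquad\tfrac{a-k}2\,e^{i(k+1)\theta}.
\end{equation}
We define
\[
 \cC:=\{tX(\theta)\mid t\geq0,\ \theta\in\RR\},\quad d(\xi):=\dist(\xi,\cC),\quad D(\xi):=d(\xi)^2|\xi|^{q-2}.
\]
Then $\cC$ is a closed cone, $\cC\setminus\{0\}$ is a smooth embedded surface, and $d(\xi)^q\leq D(\xi)\leq|\xi|^q$. Rotations of $z$ and of the two complex components give symmetries of $\cC$ which take $X(0)$ to any $X(\theta)$. In particular, $|X(\theta)|$ is constant.

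For $k=\pm1,\pm2$, let $\xi_k\in\CC^2$ consist of the first two entries of the $|k|$-th complex row of $\xi$, conjugated if $k<0$. By \eqref{row}, the minors $\mu_{kl}(\xi):=\det(\xi_k,\xi_l)$ satisfy
\[
 \mu_{kl}(tX(\theta))=ia(l-k)\,t^2e^{i(k+l)\theta}.
\]
Let $\Delta(\xi,\zeta)$ be $-1/(2a^2)$ times the determinant of the $4\times4$ matrix with rows $(\xi_k,\zeta_k)$, $k=-2,-1,1,2$. It is real, it is bilinear in the minors of $\xi$ and of $\zeta$, and
\[
 \Delta(\xi,\xi)=0,\qquad \Delta(\xi-\zeta,\zeta)=\Delta(\xi,\zeta).
\]
Laplace expansion gives
\begin{equation}\label{Pi}
\begin{aligned}
 &\Delta\big(tX(\theta),sX(\theta')\big)=t^2s^2\,\Pi(\theta-\theta'),\\
 &\Pi(\theta):=8-9\cos\theta+\cos3\theta=4(1-\cos\theta)^2(2+\cos\theta).
\end{aligned}
\end{equation}

The idea of separating the gradients of a singular homogeneous map by null Lagrangians is taken from \textsc{\v Sver\'ak} and \textsc{Yan} \cite{SY02}. Here, the null Lagrangian depends on the base point.

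\begin{lem}\label{lem:cacc}
For every $X\in\cC\setminus\{0\}$ there is a real linear combination $P_X$ of $2\times2$ minors, with coefficients bounded by $C$, such that
\begin{equation}\label{PX}
 P_X(\xi-X)\geq c\,|\xi-X|^2\quad\text{for all }\xi\in\cC.
\end{equation}
Moreover, for all $u\in W^{1,2}(B_{2r};\RR^M)$ and $b\in\RR^M$,
\begin{equation}\label{cacc}
 \fint_{B_r}|\nabla u-X|^2\,dx\leq C\fint_{B_{2r}}\Big(\frac{|u-Xx-b|^2}{r^2}+d(\nabla u)^2\Big)\,dx .
\end{equation}
\end{lem}

\begin{proof}
By scaling and symmetry, we may take $X=X(0)$. Let $\xi=tX(\theta)$ with $|\theta|\leq\pi$, so that $|\xi-X|^2\leq C((t-1)^2+t\theta^2)$. Let $J_k$ be the Jacobian determinant of the $k$-th complex component with respect to $(x_1,x_2)$. By \eqref{wirt},
\[
 J_k(\xi-X)=ak(t-1)^2+t\Big[(k+a)^2\sin^2\tfrac{(k-1)\theta}2-(k-a)^2\sin^2\tfrac{(k+1)\theta}2\Big].
\]
Hence $P_X:=3J_1-J_2+K\Delta(\cdot,X)$ satisfies
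\[
 P_X(\xi-X)=a(t-1)^2+t\,\gamma(\theta)+Kt^2\Pi(\theta),\qquad \gamma(\theta)=\eps(6-\eps)\theta^2+O(\theta^4).
\]
This gives \eqref{PX} for $|\theta|\leq\theta_0$, with a small $\theta_0>0$ independent of $K\geq0$. For $\theta_0\leq|\theta|\leq\pi$, we have $\Pi(\theta)\geq c$. The quantity $(\max|\gamma|+1)t$ is then dominated by $\frac a2(t-1)^2$ for small $t$, and by $Kt^2\Pi(\theta)$ for all other $t$ if $K$ is large. This proves \eqref{PX}.

Comparing with a nearest point in $\cC$, we infer that
\[
 P_X(\xi-X)\geq c|\xi-X|^2-Cd(\xi)^2\quad\text{for every }\xi\in\RR^{M\times N}.
\]
For a cut-off function $\varphi$ and $v:=u-Xx-b$, we have $\int P_X(\nabla(\varphi v))\,dx=0$. Expanding this identity and using Young's inequality gives \eqref{cacc}.
\end{proof}

To identify the exact solutions of $\nabla v\in\cC$, we use the following result.

\begin{thm}[{\sc Lamy, Lorent} and {\sc Peng} \cite{LLP20}]\label{thm:LLP}
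Let $\omega\subset\CC$ be bounded and open, and let $H:\omega\to\CC$ be a Lipschitz function such that $|H_w|=\frac12$ and $H_{\bar w}=\frac43(H_w)^3$ a.e. Then $\nabla H$ is locally Lipschitz outside a locally finite subset of $\omega$.
\end{thm}

\begin{lem}\label{lem:class}
Let $v\in W^{1,2}_\loc(\RR^N;\RR^M)$ with $\nabla v\in\cC$ a.e. Then either $\nabla v$ is constant, or $\nabla v(x)=\nabla u_*(\lambda z+b)$ for some $\lambda\in\RR\setminus\{0\}$ and $b\in\CC$.
\end{lem}

\begin{proof}
The map $v$ depends only on $z$, and its last $M-4$ components are constant. Let $g,h$ be its complex components and write $\nabla v=tX(\theta)$. By \eqref{wirt},
\begin{equation}\label{beltrami}
 g_z=\tfrac{1+a}2\,t,\qquad g_{\bar z}=-\tfrac{1-a}{1+a}\,e^{2i\theta}g_z ,
\end{equation}
so $g$ is quasiregular. We use standard facts on such maps from \cite{AIM09}. If $g$ is constant, then $\nabla v=0$. Otherwise, $t>0$ a.e., and $g$ is locally quasiconformal outside a discrete set. There, $H:=h\circ g^{-1}$ is locally a Sobolev function and the chain rule applies.

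The matrix $\nabla h(\nabla g)^{-1}$ depends only on $\theta$. It can therefore be read off from $u_*$, whose second component is the function $w^2/|w|$ of the first one. We get that
\[
 H_w=\tfrac32e^{i\theta},\qquad H_{\bar w}=-\tfrac12e^{3i\theta},\qquad\text{where }\theta=\theta(g^{-1}(w)).
\]
Theorem~\ref{thm:LLP} applies to $iH/3$. Thus, near every point outside a closed countable set $\Sigma\subset\CC$, the map $g$ is injective and $e^{i\theta}$ is a Lipschitz function of $g$. In $\CC\setminus\Sigma$, the coefficient of the Beltrami equation in \eqref{beltrami} is then locally H\"older continuous, whence $g$ is a local $C^1$-diffeomorphism. Consequently, the coefficient is locally Lipschitz and $g\in W^{2,2}_\loc$. So $t$ is positive, continuous and in $W^{1,2}_\loc(\CC\setminus\Sigma)$.

Let $\partial$ and $\partial^\perp$ be the derivatives in the directions $e_\theta$ and $e_\theta^\perp$. By \eqref{row}, the real and imaginary parts of $\operatorname{curl}\nabla v=0$ read
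\[
 (a-k^2)\,\partial\theta=a\,\partial^\perp\log t,\qquad \partial\log t=-\eps\,\partial^\perp\theta\qquad(k=1,2).
\]
In particular, $\partial\theta=\partial^\perp\log t=0$. The function $\phi:=t^{-1/\eps}e^{i\theta}$ thus satisfies $\partial\phi=\phi\,\partial^\perp\theta$ and $\partial^\perp\phi=i\phi\,\partial^\perp\theta$. This means that $\nabla\phi$ is a real multiple of the identity, i.e., $\phi$ is holomorphic with real derivative. As $\CC\setminus\Sigma$ is connected, $\phi=\lambda z+b$ with $\lambda\in\RR$. Finally, $\nabla v=\nabla u_*(\phi)$.
\end{proof}

The next proof rests on the positivity of $\Pi$, in the same way as the compactness theorem for the Aviles--Giga functional in \cite{ADM99}.

\begin{lem}\label{lem:comp}
Let $v_j$ be defined on balls exhausting $\RR^N$. Suppose that $(\nabla v_j)$ is bounded in $L^2_\loc$ and that $d(\nabla v_j)\to0$ in $L^2_\loc$. Then a subsequence of $(\nabla v_j)$ converges strongly in $L^2_\loc$ to $\nabla v$, with $v$ as in Lemma~\ref{lem:class}.
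\end{lem}

\begin{proof}
After adding constants and passing to a subsequence, $v_j\rightharpoonup v$ in $W^{1,2}_\loc$, and $(\nabla v_j)$ generates a Young measure $\nu_x$ supported in $\cC$. Let $t_jX(\theta_j)$ be a measurable choice of a point of $\cC$ nearest to $\nabla v_j$. We may also assume that the measures $t_j(x)^2\delta_{\theta_j(x)}\,dx$ converge weakly$^*$ to a measure $\sigma$ on $\RR^N\times(\RR/2\pi\ZZ)$.

The minors of $\nabla v_j$ converge to those of $\nabla v$ as distributions. For $\mu_{-1,1}$, this shows that the first marginal of $\sigma$ is absolutely continuous. Writing $\sigma=\sigma_x\,dx$, we obtain that
\begin{equation}\label{minors}
 \mu_{kl}(\nabla v(x))=\int\mu_{kl}(X(\theta))\,d\sigma_x(\theta)\quad\text{for a.e.\ }x.
\end{equation}
By \eqref{Pi},
\[
 0=\Delta(\nabla v(x),\nabla v(x))=\iint\Pi(\theta-\theta')\,d\sigma_x(\theta)\,d\sigma_x(\theta').
\]
Therefore $\sigma_x$ is concentrated at a single angle $\theta(x)$. By lower semicontinuity, $\sigma_x$ dominates the angular marginal of $t^2\nu_x$. Hence $\nu_x$ lives on one ray of $\cC$, and its barycenter is $\nabla v(x)=t(x)X(\theta(x))$ with $t(x)\geq0$. Now \eqref{minors} says that the mass of $\sigma_x$ is $t(x)^2$. This means that $|\nabla v_j|^2\to|\nabla v|^2$ as distributions, which implies strong convergence.
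\end{proof}

\section{An a priori estimate and a singular example}

For a ball $B$, let
\[
 m(u;B):=\Big(\fint_B|\nabla u|^2\,dx\Big)^{1/2}.
\]
We call $u\in W^{1,2}_\loc(U;\RR^M)$ \emph{regular} in $U$ if $r^\beta m(u;B_r(x))$ stays bounded as $r\to0$, locally uniformly in $x\in U$. Since $\beta<\eps$, the only regular maps among those of Lemma~\ref{lem:class} are the affine ones. We first show by blow-up, following the scaling method of \cite{Si97}, that regularity comes with a bound.

\begin{lem}\label{lem:morrey}
If $u$ is regular in $\RR^N$, then for $x\in B_1$ and $0<r\leq\frac12(1-|x|)$,
\[
 (1-|x|)^{N/2}\,r^\beta\,m(u;B_r(x))\leq C\big(m(u;B_1)+\|d(\nabla u)\|_{L^q(B_1)}\big).
\]
\end{lem}

\begin{proof}
The supremum of the left-hand side is finite because $u$ is regular. Suppose that there are maps $u_j$ with $m(u_j;B_1)+\|d(\nabla u_j)\|_{L^q(B_1)}\leq1$ for which this supremum $S_j$ tends to infinity. Choose $(x_j,r_j)$ at which the left-hand side is at least $S_j/2$, and set $L_j:=m(u_j;B_{r_j}(x_j))$. Since $L_j\leq r_j^{-N/2}$, we have $(1-|x_j|)/r_j\to\infty$. Moreover, $L_jr_j^\beta\geq S_j/2$.

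The maps $v_j(x):=u_j(x_j+r_jx)/(r_jL_j)$ satisfy $m(v_j;B_1)=1$. For every fixed ball $B_R(y)$ and all large $j$,
\[
 m(v_j;B_R(y))\leq 2^{1+N/2}R^{-\beta},\qquad \int_{B_R(y)}d(\nabla v_j)^q\,dx\leq L_j^{-q}r_j^{-N}\leq(2/S_j)^q,
\]
where we used that $\beta q\geq N$. Lemma~\ref{lem:comp} yields a limit $v$ with $m(v;B_1)=1$ and $m(v;B_R(y))\leq CR^{-\beta}$ for all balls. Letting $R\to0$, we see that $v$ is regular and thus affine. Letting $R\to\infty$, we get $\nabla v=0$, a contradiction.
\end{proof}

\begin{prop}[a priori estimate]\label{prop:apriori}
There is a constant $C_0>0$ such that every compactly supported map $u$ which is regular in $\RR^N$ satisfies
\[
 \big|\{|\nabla u|>\lambda\}\big|\leq C_0\,\lambda^{-q}\int_{\RR^N}d(\nabla u)^q\,dx\qquad\text{for all }\lambda>0 .
\]
\end{prop}

\begin{proof}
We use the covering scheme of \cite{CP98}, in the form given in \cite{AMi07}.

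\step1 For every $\kappa>0$ there is $\tau>0$ with the following property. If $v$ is regular in $\RR^N$ and
\[
 m(v;B_R)\leq1\quad\text{and}\quad\fint_{B_R}d(\nabla v)^q\,dx\leq\tau^q\qquad\text{for all }R\geq1,
\]
then $\fint_{B_1}|\nabla v|^2\chi_{\{|\nabla v|>2\}}\,dx\leq\kappa$.

Indeed, let $v_j$ be counterexamples for $\tau=1/j$. By Lemma~\ref{lem:comp}, we may assume that $\nabla v_j\to\nabla v$ in $L^2_\loc$. Lemma~\ref{lem:morrey}, rescaled to arbitrarily large balls, gives bounds that are uniform in $j$, so $v$ is regular. Thus $\nabla v$ is a constant of modulus at most $1$. On $\{|\nabla v_j|>2\}$ we then have $|\nabla v_j|\leq2|\nabla v_j-\nabla v|$, which contradicts the choice of $v_j$.

\step2 We may assume that $I:=\int d(\nabla u)^q\,dx<\infty$. Let
\[
 G(\lambda):=\int_{\{|\nabla u|>\lambda\}}|\nabla u|^2\,dx .
\]
For a.e.\ $x$ with $|\nabla u(x)|>\lambda$, there is a largest ball $B$ centered at $x$ such that
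\[
 \max\Big\{\lambda^{-2}\fint_B|\nabla u|^2\,dx,\ (\tau\lambda)^{-q}\fint_Bd(\nabla u)^q\,dx\Big\}=1,
\]
and the maximum is less than $1$ for all larger concentric balls. Such a ball satisfies
\[
 \lambda^2|B|\leq\frac43\int_{B\cap\{|\nabla u|>\lambda/2\}}|\nabla u|^2\,dx+\tau^{-q}\lambda^{2-q}\int_Bd(\nabla u)^q\,dx .
\]
Choose a disjoint family of these balls whose fivefold enlargements cover almost all of $\{|\nabla u|>\lambda\}$. Step 1, applied to $u/\lambda$ on each enlarged ball, gives
\[
 G(2\lambda)\leq5^N\kappa\big(\tfrac43G(\lambda/2)+\tau^{-q}\lambda^{2-q}I\big).
\]
Fix $\kappa$ with $\frac43\,5^N4^{q-2}\kappa\leq\frac12$. For every $\lambda_0$, the finite number $S:=\sup_{\lambda\leq\lambda_0}\lambda^{q-2}G(\lambda)$ then satisfies $S\leq\frac12S+CI$. Hence $G(\lambda)\leq C\lambda^{2-q}I$, and the assertion follows.
\end{proof}

The estimate fails in the presence of singular fibers.

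\begin{ex}\label{ex:fiber}
Let $\varphi\in C_c^\infty(\{|z|<\frac12\})$ be equal to $1$ for $|z|\leq\frac14$. Let $U=U(z)$ be the $\ZZ^2$-periodic extension of $\varphi u_*$ from the cell $Y:=(-\frac12,\frac12)^2$. For $|z|<\frac14$, we have $D(\nabla U)=0$ and $|\nabla U|=|X(0)|\,|z|^{-1/p}$. Therefore
\begin{equation}\label{fiber}
 \int_Y\big(|\nabla U|^p+D(\nabla U)\big)\,dz\leq C\quad\text{and}\quad\big|Y\cap\{|\nabla U|\geq2\Lambda\}\big|\geq c\,\Lambda^{-2p}
\end{equation}
for all large $\Lambda$.
\end{ex}

We choose a density that rewards this failure. Let $\eta:[0,\infty)\to[0,1]$ be continuous, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$, and define
\begin{equation}\label{deff}
 f(\xi):=|\xi|^p+D(\xi)+A\,\eta\big(|\xi|/\Lambda\big),\qquad A:=\frac{\Lambda^q}{2^qC_0}.
\end{equation}
This function satisfies \eqref{f0}--\eqref{f2}, and $f(0)=A$. By \eqref{fiber},
\[
 \int_Yf(\nabla U)\,dz\leq C+A-cA\Lambda^{-2p}.
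\]
Since $q>2p$, we can fix $\Lambda$ so large that the right-hand side is at most $A-1$. From now on, $F$ and $\bar F$ refer to \eqref{deff}. Analyticity is arranged at the very end.

\begin{prop}[upper bound]\label{prop:ub}
For every bounded open set $\Omega\subset\RR^N$,
\[
 \bar F(0;\Omega)\leq(A-1)|\Omega| .
\]
\end{prop}

\begin{proof}
The maps $u_j(x):=j^{-1}U(jz)$ converge weakly to $0$ in $W^{1,p}(\Omega;\RR^M)$, and $F(u_j;\Omega)\to|\Omega|\int_Yf(\nabla U)\,dz$ by periodicity.
\end{proof}

\section{The lower bound}\label{sec:lb}

In this section, we show that a map of finite energy is regular as soon as it varies along every vertical line. We begin with a decay estimate of the kind used in partial regularity theory \cite{Ev86}.

\begin{lem}\label{lem:decay}
There are $\vartheta\in(0,\frac14)$ and $\kappa_0\in(0,1)$ such that the following holds. If $X\in\cC$, $0<E\leq\kappa_0|X|$,
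\[
 \fint_{B_r}|\nabla u-X|^2\,dx\leq E^2\quad\text{and}\quad\fint_{B_r}d(\nabla u)^2\,dx\leq\kappa_0^2E^2,
\]
then there is $X'\in\cC$ with $\fint_{B_{\vartheta r}}|\nabla u-X'|^2\,dx\leq\vartheta E^2$.
\end{lem}

\begin{proof}
We may assume that $r=1$ and $X=X(0)$. Let $\cT$ be the tangent space of $\cC$ at $X$, and note that
\begin{equation}\label{tangent}
 \dist(\zeta,\cT)\leq d(X+\zeta)+C|\zeta|^2\quad\text{for all }\zeta\in\RR^{M\times N}.
\end{equation}
Suppose that for a given $\vartheta$, the assertion fails with $\kappa_0=1/j$ for some $u_j$ and $E_j$. Choose $b_j$ such that $v_j:=(u_j-Xx-b_j)/E_j$ has mean zero. Along a subsequence, $v_j\to v$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$. By \eqref{tangent}, $\dist(\nabla v_j,\cT)\to0$ in $L^1(B_1)$, so $\nabla v\in\cT$ a.e.

Due to \eqref{PX}, $P_X\geq c|\cdot|^2$ on $\cT$. The proof of \eqref{cacc} therefore gives a Caccioppoli inequality for all derivatives of the mollifications of $v$. It follows that $v$ is smooth and that $|\nabla^2v|\leq C$ in $B_{1/2}$. Choose $X_j\in\cC$ with $X_j=X+E_j\nabla v(0)+o(E_j)$. By \eqref{cacc},
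\[
 \limsup_{j\to\infty}\frac1{E_j^2}\fint_{B_\vartheta}|\nabla u_j-X_j|^2\,dx\leq\frac C{\vartheta^2}\fint_{B_{2\vartheta}}|v-v(0)-\nabla v(0)x|^2\,dx\leq C\vartheta^2 .
\]
This is a contradiction once $\vartheta$ is fixed with $C\vartheta<1$.
\end{proof}

The next lemma is our substitute for the exact constraint in \cite{Kr12}. Where the gradient is large and nearly constant, the vertical derivative is small enough to remain negligible when integrated over a length of order one.

\begin{lem}\label{lem:freeze}
There is $\kappa_1\in(0,1)$, and for every $\cE>0$ there is $\rho_0>0$, such that the following holds. Let $\rho\leq\rho_0$ and $X\in\cC$, and suppose that
\[
 |X|\geq\rho^{-\beta},\qquad\fint_{B_{2\rho}}|\nabla u-X|^2\,dx\leq\kappa_1^2|X|^2,\qquad\int_{B_{2\rho}}D(\nabla u)\,dx\leq\cE .
\]
Then
\[
 \fint_{B_\rho}|\partial_Nu|\,dx\leq C\rho^2|X| .
\]
\end{lem}

\begin{proof}
Fix $y\in B_\rho$. Set $\rho_i:=\vartheta^i\rho$ and $E_i:=2^{N/2}\kappa_1\vartheta^{i/2}|X|$, and let $n$ be the first index with $\vartheta^n\leq\rho^4$. We construct $X_0=X,X_1,\dots,X_n\in\cC$ such that
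\begin{equation}\label{iter}
 \fint_{B_{\rho_i}(y)}|\nabla u-X_i|^2\,dx\leq E_i^2 .
\end{equation}
For $i=0$, this holds by assumption. Suppose that $X_0,\dots,X_i$ have been found for some $i<n$. By \eqref{iter}, $|X_{l+1}-X_l|\leq(1+\vartheta^{-N/2})E_l$ for $l<i$. If $\kappa_1$ is small enough, this gives $|X_i|\geq\frac12|X|$ and $E_i\leq\kappa_0|X_i|$.

To estimate $d(\nabla u)$, let $L:=\kappa_0|X|/8$. At points with $|\nabla u|\leq L$, we have $|\nabla u-X_i|\geq\frac14|X|$, and thus
\[
 d(\nabla u)\leq L\leq\tfrac12\kappa_0|\nabla u-X_i| .
\]
At all other points, $d(\nabla u)^2\leq L^{2-q}D(\nabla u)$. Since $\rho_i>\rho^5$ and $|X|^{-q}\leq\rho^{5N+5}$, we obtain that
\[
 \fint_{B_{\rho_i}(y)}d(\nabla u)^2\,dx\leq\tfrac14\kappa_0^2E_i^2+C\cE\,|X|^{2-q}\rho_i^{-N}\leq\tfrac14\kappa_0^2E_i^2+C\cE\rho^5|X|^2 .
\]
On the other hand, $E_i^2\geq\kappa_1^2\rho^4|X|^2$. For $\rho\leq\rho_0(\cE)$, the right-hand side is therefore at most $\kappa_0^2E_i^2$, and Lemma~\ref{lem:decay} provides $X_{i+1}$.

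The last column of $X_n$ vanishes. Hence the mean of $|\partial_Nu|$ over $B_{\rho_n}(y)$ is at most $E_n\leq C\rho^2|X|$. We conclude by covering $B_\rho$ with at most $C(\rho/\rho_n)^N$ such balls.
\end{proof}

Let $Q$ be an open cube with sides parallel to the axes, and let $u$ be continuous on $\bar Q$. Consider the oscillation of $u$ on the middle half of a vertical segment crossing $Q$, and let $o(u;Q)$ be its infimum over all such segments. For $Q=(-1,1)^N$, this is
\[
 o(u;Q)=\inf_{x'\in(-1,1)^{N-1}}\ \osc_{|s|\leq1/2}\,u(x',s).
\]

\begin{prop}\label{prop:reg}
Let $u\in W^{1,p}(Q;\RR^M)$ with $\int_QD(\nabla u)\,dx<\infty$. If $o(u;Q)>0$, then $u$ is regular in $Q$.
\end{prop}

\begin{proof}
By scaling, we may assume that $Q=(-1,1)^N$. Let $\cE:=1+\int_QD(\nabla u)\,dx$. In this proof, constants may depend on $u$. Suppose that $u$ is not regular.

\step1 Choice of a tube.\\
Let $w(x):=\dist(x,\partial Q)$. The function
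\[
 \Phi(x,r):=w(x)\,r^\beta\,m(u;B_r(x)),\qquad 0<r\leq\tfrac12w(x),
\]
is unbounded. Since $p>N$, we have $m(u;B_r(x))\leq C/r$. The supremum $S_j$ of $\Phi$ over $\{r\geq1/j\}$ is therefore finite, and $S_j\to\infty$. Choose $x_j=(x_j',s_j)$ and $r_j\geq1/j$ with $\Phi(x_j,r_j)\geq S_j/2$. With $L_j:=m(u;B_{r_j}(x_j))$, we get that
\begin{equation}\label{scales}
 \frac{w(x_j)}{r_j}\to\infty,\qquad r_j\to0,\qquad L_jr_j^\beta\to\infty,\qquad L_jr_j\leq C .
\end{equation}
Let $I_j$ be the smallest interval containing $s_j$ and $[-\frac12,\frac12]$. For $s\in I_j$, we have $w(x_j',s)\geq\frac12w(x_j)$. Let $b_j$ be the mean of $u$ over $B_{r_j}(x_j)$, and define
\[
 v_{j,s}(x):=\frac{u\big((x_j',s)+r_jx\big)-b_j}{r_jL_j},\qquad s\in I_j .
\]
For $1\leq R\leq w(x_j)/(4r_j)$, the definition of $S_j$ and \eqref{scales} give
\begin{equation}\label{unif}
 m(v_{j,s};B_R)\leq4,\qquad\int_{B_R}d(\nabla v_{j,s})^q\,dx\leq(L_jr_j^\beta)^{-q}\cE\to0,
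\end{equation}
uniformly in $s\in I_j$. By Lemma~\ref{lem:comp}, after passing to a subsequence, $v_{j,s_j}\to v$ in $W^{1,2}_\loc$, where $v$ is as in Lemma~\ref{lem:class} and $m(v;B_1)=1$. Hence there are a point $e=(e',0)$, a matrix $X\in\cC\setminus\{0\}$ and $\delta\in(0,1)$ such that
\begin{equation}\label{flat}
 |\nabla v-X|\leq\tfrac12\kappa_1|X|\quad\text{in }B_{2\delta}(e).
\end{equation}
Let $\omega:=\{x'\in\RR^{N-1}\mid|x'-e'|<\delta/2\}$ and $\omega_j:=x_j'+r_j\omega$.

\step2 The profile persists as long as the cross-section has not changed.\\
Consider the continuous function
\[
 \gamma_j(s):=\fint_\omega\big|v_{j,s}(x',0)-v_{j,s_j}(x',0)\big|\,dx',
\]
and let $I_j'$ be the largest subinterval of $I_j$ containing $s_j$ on which $\gamma_j\leq r_j^{1/2}$. We claim that
\begin{equation}\label{persist}
 \sup_{s\in I_j'}\|\nabla v_{j,s}-\nabla v\|_{L^2(B_{2\delta}(e))}\to0 .
\end{equation}
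Take any $t_j\in I_j'$. The traces of $v_{j,t_j}$ on $\omega\times\{0\}$ converge in $L^1$ to that of $v$. Together with \eqref{unif}, this shows that $(v_{j,t_j})$ is bounded in $W^{1,2}_\loc$. By Lemma~\ref{lem:comp}, every subsequence has a further subsequence converging strongly to a map $\tilde v$ as in Lemma~\ref{lem:class}, and $\tilde v=v$ on $\omega\times\{0\}$. Both maps depend only on $z$, and each is real-analytic outside at most one point of $\CC$. Since $N\geq3$, they agree on an open subset of $\CC$. Thus $\tilde v=v$, which proves \eqref{persist}.

\step3 The cross-section does not change.\\
Let $\rho:=\delta r_j$. By \eqref{scales}, \eqref{flat} and \eqref{persist}, for large $j$ we can apply Lemma~\ref{lem:freeze} to $u$ and the matrix $L_jX$ on each ball of radius $2\rho$ centered at $(x_j'+r_je',s)$, $s\in I_j'$. The integral of $|\partial_Nu|$ over the concentric ball of radius $\rho$ is thus at most $Cr_j^{N+2}L_j$. The tube $\omega_j\times I_j'$ is covered by at most $C/r_j$ of these smaller balls, whence
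\begin{equation}\label{drift}
 \fint_{\omega_j}\int_{I_j'}|\partial_Nu(x',s)|\,ds\,dx'\leq Cr_j^2L_j .
\end{equation}
It follows that $\gamma_j\leq Cr_j$ on $I_j'$. For large $j$, this is less than $r_j^{1/2}$, so $I_j'=I_j$ by maximality. Now \eqref{drift} and \eqref{scales} give $o(u;Q)\leq Cr_j\to0$, a contradiction.
\end{proof}

\begin{prop}[lower bound]\label{prop:lb}
Let $\psi\in C^1(\bar Q;\RR^M)$ with $o(\psi;Q)>0$. Then
\[
 \liminf_{\sigma\to0^+}\bar F(\sigma\psi;Q)\geq A|Q| .
\]
\end{prop}

\begin{proof}
Let $Q'$ be an open cube with closure in $Q$, and let $\varphi\in C_c^\infty(Q;[0,1])$ be equal to $1$ on $Q'$. Fix $\sigma>0$, and let $u_j\rightharpoonup\sigma\psi$ in $W^{1,p}(Q;\RR^M)$ with $F(u_j;Q)<\infty$. Since $p>N$, the convergence is uniform, so $o(u_j;Q)>0$ for large $j$. By Proposition~\ref{prop:reg}, $u_j$ is regular in $Q$, and thus $\varphi u_j$ is regular in $\RR^N$. As $\cC$ is a cone,
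\[
 d(\nabla(\varphi u_j))\leq d(\nabla u_j)+|u_j|\,|\nabla\varphi| .
\]
Proposition~\ref{prop:apriori} and the choice of $A$ in \eqref{deff} yield
\[
 A\,\big|Q'\cap\{|\nabla u_j|>\Lambda\}\big|\leq\int_QD(\nabla u_j)\,dx+\|u_j\|_{L^\infty}^q\|\nabla\varphi\|_{L^q}^q .
\]
Consequently,
\[
 F(u_j;Q)\geq\int_QD(\nabla u_j)\,dx+A\,\big|Q'\cap\{|\nabla u_j|\leq\Lambda\}\big|\geq A|Q'|-\|u_j\|_{L^\infty}^q\|\nabla\varphi\|_{L^q}^q .
\]
Hence $\bar F(\sigma\psi;Q)\geq A|Q'|-\sigma^q\|\psi\|_{L^\infty}^q\|\nabla\varphi\|_{L^q}^q$. We let $\sigma\to0^+$, and then let $Q'$ increase to $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first work with the density \eqref{deff}. Since $f$ is continuous and $f(0)=A$, every smooth $\psi$ and every bounded open set $U$ satisfy
\begin{equation}\label{trivial}
 \limsup_{\sigma\to0^+}\bar F(\sigma\psi;U)\leq\lim_{\sigma\to0^+}F(\sigma\psi;U)=A|U| .
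\end{equation}

\step1 Failure of \eqref{add}.\\
Choose finitely many cubes $Q_k$, whose closures are pairwise disjoint and contained in $\Omega$, such that $A\sum_k|Q_k|\geq(A-\frac18)|\Omega|$. In the middle half of each $\bar Q_k$, select two horizontal cross-sections. Let $\psi_1,\psi_2\in C_c^\infty(\Omega;\RR^M)$ have disjoint supports, with $\psi_i$ nonzero everywhere on the $i$-th cross-section of every cube. Then $o(\psi_i;Q_k)>0$ for all $i$ and $k$. Since $f\geq0$, Proposition~\ref{prop:lb} gives
\[
 \liminf_{\sigma\to0^+}\bar F(\sigma\psi_i;\Omega)\geq\sum_k\liminf_{\sigma\to0^+}\bar F(\sigma\psi_i;Q_k)\geq(A-\tfrac18)|\Omega| .
\]
We combine this with Proposition~\ref{prop:ub}, and with \eqref{trivial} for $\psi_1+\psi_2$. For small $\sigma$, the maps $u_i:=\sigma\psi_i$ then satisfy
\begin{equation}\label{gap1}
 \bar F(u_1+u_2;\Omega)+\bar F(0;\Omega)\leq\bar F(u_1;\Omega)+\bar F(u_2;\Omega)-\tfrac12|\Omega| .
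\end{equation}

\step2 Failure of subadditivity.\\
Let $Q:=(-1,1)^N$, and let $\psi=\psi(x_N)$ be smooth, zero for $x_N\leq0$ and nonzero at $x_N=\frac12$. Set
\[
 U_1:=Q\cap\{x_N<0\},\qquad U_2:=Q\cap\{x_N>-\tfrac1{4A}\},
\]
and note that $A\geq1$. By Proposition~\ref{prop:ub} and \eqref{trivial},
\[
 \limsup_{\sigma\to0^+}\big(\bar F(\sigma\psi;U_1)+\bar F(\sigma\psi;U_2)\big)\leq(A-1)|U_1|+A|U_2|=(A-\tfrac38)|Q| .
\]
In view of Proposition~\ref{prop:lb}, the map $u:=\sigma\psi$ with small $\sigma$ satisfies
\begin{equation}\label{gap2}
 \bar F(u;U_1)+\bar F(u;U_2)\leq\bar F(u;Q)-\tfrac14|Q| .
\end{equation}

\step3 Analyticity.\\
By \textsc{Whitney}'s approximation theorem \cite{Wh34}, there is a real-analytic function $\tilde f$ with $f\leq\tilde f\leq f+\frac18$. It also satisfies \eqref{f0}--\eqref{f2}. Replacing $f$ by $\tilde f$ increases each value $\bar F(\cdot\,;U)$ by an amount between $0$ and $\frac18|U|$. Since $|U_1|+|U_2|\leq\frac98|Q|$, assertions (i) and (ii) follow from \eqref{gap1} and \eqref{gap2}.
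\end{proof}

\begin{rem}
The construction needs two variables for the cross-section of a fiber, a third one along the fiber, and four components for \eqref{Pi}. It gives no information for $N=2$ or $M\leq3$, and the density is not frame-indifferent. We have not tried to optimize $q$, and we do not know the smallest ratio $q/p$ for which integral representation can fail.
\end{rem}

\end{document}
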